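# Geometric superrigidity for manifolds with no focal points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every map from a compact irreducible locally symmetric space of noncompact type and rank at least two into a compact real-analytic manifold with no focal points is homotopic to a totally geodesic map. For actions of the corresponding lattices on smooth manifolds with no focal points, either there is a fixed point, possibly at infinity, or the Tits building embeds isometrically in the ideal boundary. The proofs replace the Bochner formula with a sharp Poincaré inequality on the building.

## 1. Introduction

A complete Riemannian manifold has **no focal points** when, in its universal cover, the distance from each point is a convex function. Nonpositive curvature implies this, but compact examples may have some positive curvature [13].

Two classical theorems assert that every map from a compact manifold $M$ into a compact manifold of nonpositive curvature is homotopic to a totally geodesic map. In that of Eells–Sampson [8], $M$ has nonnegative Ricci curvature. In the geometric superrigidity theorem of Mok–Siu–Yeung [20] and Jost–Yau [14], $M$ is an irreducible locally symmetric space of higher rank. Dibble [6] extended the first to targets with no focal points. This paper concerns the second.

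Throughout, $X$ is an irreducible symmetric space of noncompact type and rank $r\ge2$, and $G$ is the identity component of its isometry group. An **$r$-slab** is an isometrically embedded $\mathbb R^r\times[0,\varepsilon]$ with $\varepsilon>0$.

**Theorem 1.1.** *Let $M$ be a compact manifold covered by $X$ and $N$ a compact Riemannian manifold with no focal points. Suppose that $N$ is real-analytic, or that its universal cover contains no $r$-slab. Then the following hold:*

**(a)** *Every homotopy class of maps $M\to N$ contains a totally geodesic map;*

**(b)** *A $C^1$ map minimizes energy in its class if and only if it is totally geodesic;*

**(c)** *The totally geodesic maps in each class form a path-connected set;*

**(d)** *For any manifold $S$, each map $S\times M\to N$ is homotopic to one that is totally geodesic on every $M$-fiber.*

The next result needs neither of the two extra hypotheses, and the action need not be discrete.

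**Theorem 1.2.** *Let a torsion-free cocompact lattice $\Gamma<G$ act isometrically on a smooth, complete, simply connected manifold $Y$ with no focal points, fixing no point of $Y\cup\partial Y$. Then there is a continuous equivariant map $\varphi:\partial X\to\partial Y$ that preserves Tits angles. For each $x\in X$, there is $y\in Y$ such that, for every maximal flat $E$ through $x$, the sphere $\varphi(\partial E)$ bounds a flat through $y$. In particular, $\dim Y\ge\dim X$.*

Higher rank is necessary in Theorem 1.1, since the metric of a rank one space may be perturbed through negatively curved metrics. Analyticity is used only to extend flat strips to flat planes. I do not know whether Theorem 1.1 holds for every smooth $N$ with no focal points.

### Organization of the paper

Section 2 describes earlier methods and the sources of the ideas used here. Section 3 develops the tools, of which the main one is Lemma 3.5. Section 4 proves a general statement about group actions and deduces Theorems 1.1 and 1.2.

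## 2. Harmonic map methods

The proofs in [20] and [14], like Corlette's in rank one [5], apply a Bochner formula to a harmonic map and discard a curvature term because of its sign. They recover Margulis's Archimedean superrigidity theorem [19] for cocompact lattices; see [24] for a survey. Later extensions, such as [7], [21], and [11], also assume nonpositive curvature in some form. Without focal points, the curvature term has no sign, and the distance between two geodesics need not be convex. Dibble's substitute, the flat torus theorem, relies on the domain having a virtually Abelian fundamental group. Watkins [25] proved rank rigidity without focal points, but that result concerns the whole manifold rather than maps into it.

The argument below uses only the convexity of distance and Busemann functions. A boundary map is built as in Karlsson–Margulis [16] and Karlsson–Ledrappier [15]. Its barycenters are taken as in Besson–Courtois–Gallot [3]. A spectral estimate is then applied in the tangent space at a barycenter. This resembles Garland's method [10, 24], with the building at infinity in place of a link. Lemma 3.6 is modeled on Gleason's theorem [12], and subsection 3.5 on Adams–Ballmann [1]. Recovering a symmetric space from a building at infinity is the theme of Leeb [18].

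## 3. Preliminaries

Let $Y$ be a smooth, complete, simply connected manifold with no focal points and $y_*\in Y$ a basepoint.

### 3.1. Busemann functions

The following facts are standard [23, 9]. Each $d^2(\cdot,p)$ is strictly convex, so circumcenters and centers of mass are unique. A point $\zeta\in\partial Y$ corresponds to a limit $b_\zeta$ of functions $d(\cdot,y_n)-d(y_*,y_n)$ with $y_n\to\infty$. Each $b_\zeta$ is convex and $C^1$, and the integral curves of the unit field $V(\zeta)=-\nabla b_\zeta$ are the rays ending at $\zeta$.

For each $y$, the map $\zeta\mapsto V_y(\zeta)$ is a homeomorphism onto the unit sphere. A divergent sequence tends to $\zeta$ exactly when its directions at $y$ tend to $V_y(\zeta)$. Sequences at bounded distance have the same limits.

Convexity gives
$$b_\zeta(z)\ge b_\zeta(y)-\langle V_y(\zeta),\exp_y^{-1}z\rangle. \tag{1}$$
For a convex $C^1$ function $\Phi$ and curves $\sigma_1,\sigma_2$, the first variation formula gives
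$$\tfrac{d}{dt}\,d(\sigma_1,\sigma_2)\le|\sigma_1'+\nabla\Phi|+|\sigma_2'+\nabla\Phi|. \tag{2}$$
Thus the downward gradient flow of $\Phi$ is nonexpanding. If $\Phi$ has a minimum, every flow line converges to one.

Put
$$\tau(\zeta,\eta)=\inf_{y}\langle V_y(\zeta),V_y(\eta)\rangle.$$
The **Tits angle** is $\arccos\tau$. Along a ray to $\eta$, the derivative $-\langle V(\zeta),V(\eta)\rangle$ of $b_\zeta$ is nondecreasing, and its limit does not depend on the ray. That limit is therefore $-\tau(\zeta,\eta)$.

**Lemma 3.1.** *Suppose $d(y_*,y_t)=ct+o(t)$ and $b_\zeta(y_t)=-ct+o(t)$, where $c>0$. Then $y_t\to\zeta$, and $b_\eta(y_t)=-c\,\tau(\eta,\zeta)t+o(t)$ for every $\eta$.*

*Proof.* The first claim follows from (1). If $\sigma:[0,T]\to Y$ is the unit-speed geodesic from $y_*$ to $y_t$, then
$$\int_0^T|\sigma'-V(\zeta)|^2=2\big(T+b_\zeta(y_t)\big)=o(t).$$
By (2) and Cauchy–Schwarz, $y_t$ is within $o(t)$ of the point at time $T$ on the ray from $y_*$ to $\zeta$. ∎

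A closed convex set $C$ is a totally geodesic submanifold with possibly nonsmooth boundary, and its tangent cones are convex [4]. The symbol $\partial C$ always denotes its ideal boundary. Rays from $C$ to $\partial C$ remain in $C$.

If $y$ minimizes $\Phi$ on $C$ and $-\nabla\Phi(y)$ is an average of vectors pointing into $C$, then $\nabla\Phi(y)=0$. This applies to centers of mass and to averages of the $b_\zeta$ with $\zeta\in\partial C$.

### 3.2. Parallel sets

Let $\sigma$ be a line with ends $\zeta^\pm$. The union $P(\sigma)$ of the lines with those ends is the minimum set of $b_{\zeta^+}+b_{\zeta^-}$. By the flat strip theorem [23, 9], it is isometric to a product $\mathbb R\times Y_\sigma$, in which $-b_{\zeta^+}$ is the first coordinate up to a constant.

A **subspace** will mean a complete totally geodesic submanifold of $Y$. Say that $Y$ **extends strips** if every flat strip lies in a flat plane. This holds when $Y$ is real-analytic, and it implies that each $P(\sigma)$ is a subspace.

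A **translate** of a subspace $\Lambda$ is a map $T:\Lambda\to Y$ such that, for each line $\sigma$ in $\Lambda$, the curve $T\sigma$ is a line with the same ends and $b_{\sigma(\infty)}\circ T\sigma=b_{\sigma(\infty)}\circ\sigma$. Its image is also called a translate.

**Lemma 3.2.** *The union $P(\Lambda)$ of the translates of $\Lambda$ is closed, convex, and isometric to a product $\Lambda\times\mathcal T$ whose $\Lambda$-fibers are the translates. If $Y$ extends strips, $P(\Lambda)$ is a subspace. Two flats with the same ideal boundary are translates of each other.*

*Proof.* For translates $T,T'$ and a line $\sigma$ in $\Lambda$, the lines $T\sigma$ and $T'\sigma$ bound a flat strip, with corresponding points directly opposite each other. Hence $d(Ty,T'y)$ is a constant $d(T,T')$, and
$$d(Ty,T'y')^2=d(y,y')^2+d(T,T')^2.$$
Geodesic interpolation between $T$ and $T'$ gives translates, as does extrapolation when strips extend. Limits of translates are translates. This proves the first two claims.

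For the last, take a point $y$ of one flat and its nearest point $y'$ in the other. Each $b_\zeta$ with $\zeta$ in their boundary agrees at $y$ and $y'$ and is affine on both flats. Matching the rays from $y$ with the asymptotic rays from $y'$ therefore defines a translate. ∎

### 3.3. Symmetric spaces

Standard structure theory may be found in [17]. Write $X=G/K$, with basepoint $o$ and Cartan decomposition $\mathfrak k\oplus\mathfrak p$. Fix a maximal Abelian $\mathfrak a\subset\mathfrak p$, with Weyl group $W$. There is an orthogonal decomposition $\mathfrak k=\mathfrak m\oplus\bigoplus_{\beta>0}\mathfrak k_\beta$ over the positive roots. The stabilizer $K_u$ of $u\in\mathfrak a$ contains $\exp\mathfrak m$, and it contains $\exp\mathfrak k_\beta$ when $\beta(u)=0$. The reflection $s_\beta$ has a representative in $\exp\mathfrak k_\beta$.

Let $u_1,\dots,u_r$ be the basis dual to the simple roots. Their $W$-images are the **vertices**. Two distinct vertices are **adjacent** if they lie in a common closed chamber. By irreducibility, $\langle u_i,u_j\rangle>0$. The vertices adjacent to $u_i$ span $\mathfrak a$, since their span contains the simple coroots orthogonal to $u_i$ and some $u_j\notin u_i^\perp$. Let $X_u$ be the parallel set in $X$ of the geodesic $e^{tu}o$.

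Write $[g,u]\in\partial X$ for the endpoint of $ge^{tu}o$. Two facts about Haar measure will be used.

- For $u$ in a fixed closed chamber, $[g,u]$ depends only on the coset of $g$ modulo a minimal parabolic subgroup. So a statement about such points that holds for almost every $g$ also holds at $gk$, for *every* $g$ and almost every $k\in K$.
- The pair $([g,u],[g,-u])$ ranges over the open conull orbit in the product of the two flag manifolds. Its measure class is therefore the product class.

**Lemma 3.3.** *Let $\mathcal O\subseteq\partial X$ be such that, in each maximal flat, the vectors pointing to $\mathcal O$, together with $0$, form a convex cone. If $\mathcal O$ contains $\partial X_u$ and $\partial X_{u'}$ for adjacent vertices $u,u'$, then $\mathcal O=\partial X$.*

*Proof.* Let $E=e^{\mathfrak a}o$, let $\Delta$ be a chamber containing $u$ and $u'$, and let $\alpha_i$ be its simple roots. Let $X_i$ be the parallel set of the wall $\ker\alpha_i$. Each $\alpha_i$ vanishes on $u$ or on $u'$, so $\partial X_i\subseteq\mathcal O$. Every chamber with the face $\Delta\cap\ker\alpha_i$ lies in $\partial X_i$.

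The unipotent radical $U$ of the stabilizer of $\Delta$ is generated by the simple root groups $U_i$, and $U_i$ preserves $X_i$. Suppose $n\in U$ and $n\partial E\subseteq\mathcal O$. The space $nX_i$ is a union of half-flats bounded by the $n$-image of the wall. Since $n$ fixes $\Delta$, each of them has at infinity a chamber with the face $\Delta\cap\ker\alpha_i$. Convexity gives $n\partial X_i\subseteq\mathcal O$, and hence $nU_i\partial E\subseteq\mathcal O$.

By induction, $\mathcal O$ contains $U\partial E$, which equals $\partial X$ by the Bruhat decomposition. ∎

**Lemma 3.4.** *Let $Z$ be a complete, simply connected manifold with a parallel distribution $\mathcal K_u$ for each vertex $u$, such that $\mathcal K_u\cap\mathcal K_{u'}=0$ for adjacent vertices. Let $F:\mathfrak a\to Z$ be locally bounded. If $F(t)$ and $F(t+su)$ always lie in the same leaf of $\mathcal K_u$, then $F$ is totally geodesic.*

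*Proof.* Write the de Rham decomposition as $Z=\mathbb R^k\times Z_1\times\dots\times Z_m$. Each $\mathcal K_u$ is the sum of a linear subspace of $\mathbb R^k$ and some of the $TZ_j$. If $TZ_j\subseteq\mathcal K_u$, then $TZ_j$ lies in no $\mathcal K_{u'}$ with $u'$ adjacent to $u$. In every case, the $Z_j$-component of $F$ is invariant along a spanning set of vertices, so it is constant.

For the Euclidean component, a mixed second difference in adjacent directions $u,u'$ lies in $\mathcal K_u\cap\mathcal K_{u'}=0$. Hence $F(t+su)-F(t)$ is independent of $t$. So $F-F(0)$ is additive and locally bounded, and thus linear. ∎

### 3.4. A Poincaré inequality

Let $K$ act on $H=L^2(K;\mathbb R^n)$ by right translations $R_k$, and let $\mu$ be the standard Gaussian measure on $\mathfrak a$. Call $v:\mathfrak a\to H$ **admissible** if
$$v(\operatorname{Ad}(k)u)=R_kv(u)\quad\text{whenever } u,\ \operatorname{Ad}(k)u\in\mathfrak a.$$
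Informally, $v(u)(k)$ depends only on $\operatorname{Ad}(k)u\in\mathfrak p$.

**Lemma 3.5.** *If $v$ is admissible and Lipschitz and $\int_{\mathfrak a}\int_Kv\,dk\,d\mu=0$, then*
$$\int_{\mathfrak a}\|v\|^2d\mu\le\int_{\mathfrak a}\|\nabla v\|^2d\mu .$$
*If equality holds, $v$ is linear.*

*Proof.* The Gaussian Poincaré inequality states that $\int|\psi|^2d\mu\le\int|\nabla\psi|^2d\mu$ when $\psi$ has mean zero, with equality only for linear $\psi$. By odd reflection, it also holds on a half-space through the origin for functions vanishing on the boundary. Equality then forces linearity on that half-space.

Decompose $H$ into the finite-dimensional eigenspaces $H_\lambda$ of the Casimir operator. It suffices to treat each component of $v$. For $\lambda=0$, apply the Gaussian inequality directly.

Suppose $v$ takes values in $H_\lambda$ with $\lambda>0$. Choose an orthonormal basis $\xi_j$ of $\mathfrak k$ adapted to the decomposition in subsection 3.3. Then
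$$\sum_j\|\xi_j\psi\|^2=\lambda\|\psi\|^2\qquad(\psi\in H_\lambda).$$
If $\xi_j\in\mathfrak m$, then $\xi_jv=0$. If $\xi_j\in\mathfrak k_\beta$, then $\xi_jv$ vanishes on $\ker\beta$. Applying the half-space inequality on both sides of that wall gives
$$\int\|\xi_jv\|^2d\mu\le\int\|\xi_j\nabla v\|^2d\mu.$$
Summing over $j$ proves the inequality.

If equality holds, each $\xi_jv$ is linear on either side of its wall. Since $v=-\lambda^{-1}\sum\xi_j^2v$, one may write
$$v(u)=L(u)+\sum_\alpha|\alpha(u)|J_\alpha,$$
where $L$ is linear, $J_\alpha\in H_\lambda$, and $\alpha$ runs over the indivisible positive roots. For $\xi\in\mathfrak k_\beta$, the function $\xi v$ is smooth off $\ker\beta$. Hence $J_\alpha$ is annihilated by $\mathfrak m$ and by every $\mathfrak k_\beta$ with $\beta\notin\mathbb R\alpha$.

Because $r\ge2$ and the root system is irreducible, some such $\beta$ is not orthogonal to $\alpha$. A representative of $s_\beta$ fixes $J_\alpha$ and carries $\mathfrak k_{s_\beta\alpha}$ and $\mathfrak k_{2s_\beta\alpha}$ to $\mathfrak k_\alpha$ and $\mathfrak k_{2\alpha}$. Since $s_\beta\alpha\notin\mathbb R\alpha$, all of $\mathfrak k$ annihilates $J_\alpha$. As $\lambda>0$, $J_\alpha=0$. ∎

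**Lemma 3.6.** *If $v$ is admissible and linear and each $v(u)$ is bounded, then each $v(u)$ is continuous on $K$.*

*Proof.* Let $K_j$ be the identity component of $K_{u_j}$, and let $Q_j$ denote averaging over $K_j$. This group contains representatives of the reflections fixing $u_j$, so
$$Q_jv(u)=\frac{\langle u,u_j\rangle}{|u_j|^2}\,v(u_j).$$
Thus $v(u_1)$ is a positive multiple of $(Q_1Q_2)^mv(u_1)$ for all $m$.

Together, $K_1$ and $K_2$ contain $\exp\mathfrak m$ and $\exp\mathfrak k_\alpha$ for every multiple $\alpha$ of a simple root, so they generate $K$. For large $m$, the image of the product map $(K_1\times K_2)^m\to K$ therefore has interior. This map is analytic, so it is a submersion almost everywhere. Hence $(Q_1Q_2)^m$ is convolution with an $L^1$ function, and $v(u_1)$ is continuous. So is each $v(u_j)$, being a multiple of $Q_jv(u_1)$. ∎

### 3.5. Invariant convex sets

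Let a torsion-free cocompact lattice $\Gamma<G$ act isometrically on $Y$. Suppose it preserves a nonempty closed convex set $C_0$ and fixes no point of $\partial C_0$. Let $C\subseteq C_0$ be a nonempty closed convex invariant set of least dimension.

Put $\delta(y)=\sum_sd^2(y,sy)$, summed over a finite generating set. This function is proper on $C$, since a divergent sequence on which it is bounded accumulates at a fixed point of $\partial C$.

**Lemma 3.7.** *No $b_\zeta$ with $\zeta\in\partial C$ is bounded above on a $\Gamma$-orbit.*

*Proof.* Otherwise, $\Psi=\sup_\gamma b_\zeta\circ\gamma$ is finite, convex, and invariant. Let $\mathcal A_y$ be the compact nonempty set of vectors $V_y(\eta)$ for which $b_\eta$ plus a constant is a limit of functions $b_\zeta\circ\gamma$ and equals $\Psi$ at $y$. All such $\eta$ lie in $\partial C$.

Let $y$ minimize $\delta+\arctan\Psi$ on $C$, and let $w$ be the shortest vector in the convex hull of $\mathcal A_y$. Then $w$ lies in the tangent cone of $C$, and the derivative of $\Psi$ along $w$ is $-|w|^2$. The vectors $-w$ and $-s_*w$ are subgradients of $\Psi$ at $y$ and $sy$, where $\Psi$ takes equal values. Hence
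$$\langle w,\exp_y^{-1}sy\rangle\ge0,\qquad\langle s_*w,\exp_{sy}^{-1}y\rangle\ge0,$$
so $d\delta(w)\le0$. The choice of $y$ forces $w=0$, and $y$ minimizes $\Psi$.

The minimum set of $\Psi$ in $C$ is closed, convex, and invariant, so it has the same dimension as $C$. At one of its interior points $z$, any $V\in\mathcal A_z$ is tangent to $C$, and $\Psi$ strictly increases along $-V$. This is a contradiction. ∎

Continuous equivariant maps $X\to C$ exist, by a partition of unity and the center of mass. They are coarsely Lipschitz and at bounded distance from one another. Fix one and call it $f$.

**Lemma 3.8.** *Let $g\in G$, $\zeta\in\partial C$, and $A(u)=\int_Kb_\zeta(f(gke^uo))\,dk$. It is impossible that $A(tu)+A(-tu)=o(t)$ for a dense set of $u\in\mathfrak a$.*

*Proof.* The statement does not depend on $f$, which will first be made harmonic for the kernel $\kappa(x,x')=\mathrm{const}\cdot e^{-d(x,x')^2}$ of integral one.

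Let $D$ be a bounded fundamental domain. For invariant measures $m,m'$ on $X\times C$ that project to volume, define the symmetric bilinear form
$$\mathcal E(m,m')=\int_{D\times C}\int_{X\times C}\kappa(x,x')\,d^2(y,y')\,dm'(x',y')\,dm(x,y).$$
The graph of $f$ has finite energy $\mathcal E(m,m)$.

Given a bound on $\mathcal E(m,m)$, the inner integral is bounded at some $(x,y)\in D\times C$. Since $\kappa(x,\cdot)$ is bounded below on $D$ and on each $sD$, both $y$ and $s^{-1}y$ are at bounded mean square distance from $m|_{D\times C}$. This bounds $\delta(y)$, hence $y$, and hence the second moment of $m|_{D\times C}$. By tightness and lower semicontinuity, a minimizer $m$ exists.

Redefine $f(x)$ to be the center of mass of $y'$ with respect to $\kappa(x,x')\,dm(x',y')$. This map is continuous and equivariant. If $m'$ is its graph, varying $m$ toward $m'$ gives $\mathcal E(m',m)\ge\mathcal E(m,m)$. Strict convexity forces $m=m'$. Thus
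$$\int\kappa(x,x')\exp_{f(x)}^{-1}f(x')\,dx'=0.$$
By (1), the continuous function
$$h(x,\eta)=\int\kappa(x,x')\big(b_\eta(f(x'))-b_\eta(f(x))\big)\,dx'$$
on the compact space $\Gamma\backslash(X\times\partial C)$ is nonnegative.

Suppose the lemma fails. Since $A$ is coarsely Lipschitz, $A(u)+A(-u)=o(|u|)$. Consider the Markov chain that starts at $(go,\zeta)$, moves the first coordinate by $\kappa$, and keeps the second. After $n$ steps, the first coordinate has the law of $gke^uo$, where $k$ is uniform and $u$ is independent of $k$. The law of $u$ may be taken symmetric under $u\mapsto-u$, because $\kappa$ is symmetric, and the mean of $|u|$ is $O(n)$. The expected sum of $h$ over $n$ steps is therefore $o(n)$.

Averaging in time gives a stationary measure for which $h$ has integral zero. Since $\kappa>0$, its support contains $X\times\{\eta\}$ for some $\eta$. So $h(\cdot,\eta)\equiv0$, and by invariance $h(o,\gamma\eta)=0$ for all $\gamma$. Equality in (1) shows that, modulo constants, every $b_{\gamma\eta}\circ f$ has the form $\langle e,\exp_{f(o)}^{-1}f(\cdot)\rangle$ with $e\in T_{f(o)}Y$.

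The left translates of $\psi(\gamma)=b_\eta(f(\gamma o))$ thus span, modulo constants, a finite-dimensional space $\mathcal L$ of Lipschitz functions on $\Gamma$. Translation preserves the Lipschitz norm, and hence some inner product on $\mathcal L$. The functionals $\psi'\mapsto\psi'(\gamma)-\psi'(1)$ form a cocycle with values in $\mathcal L^*$. Since $\Gamma$ has property (T), such cocycles are bounded [2]. So $\psi$ is bounded, contrary to Lemma 3.7. ∎

## 4. Proof of the main theorems

Theorem 1.2 is the case $C_0=Y$ of part (a) of the following. Its dimension bound holds because $\varphi$ is a continuous injection between spheres.

**Theorem 4.1.** *Let a torsion-free cocompact lattice $\Gamma<G$ act isometrically on $Y$, preserving a nonempty closed convex set $C_0$ and fixing no point of $\partial C_0$. Then the following hold:*

**(a)** *Either $\Gamma$ fixes a point of $Y$, or there is a map $\varphi$ as in Theorem 1.2;*

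**(b)** *If $Y$ extends strips or contains no $r$-slab, there is an equivariant totally geodesic map $X\to Y$.*

A fixed point gives a constant equivariant map, so assume there is none. Take $C$ and $f$ as in subsection 3.5. Then $C$ is unbounded, so $\partial C\ne\emptyset$.

**Lemma 4.2.** *There are $c>0$ and a Borel equivariant map $\varphi$ into $\partial C$, defined on a subset of $\partial X$ of full measure in each $G$-orbit, with the following properties. For all nonzero $u,u'\in\mathfrak a$ and almost every $g$, the path $y_t=f(ge^{tu}o)$ satisfies the hypotheses of Lemma 3.1 with speed $c|u|$ and limit $\varphi[g,u]$, and*
$$\tau(\varphi[g,u],\varphi[g,u'])=\cos\angle(u,u'). \tag{3}$$

*Proof.* Each $e^u\ne1$ acts ergodically on $\Gamma\backslash G$ [22]. By Kingman's theorem,
$$\ell(u)=\lim_{t\to\infty}t^{-1}d\big(f(go),f(ge^{tu}o)\big)$$
exists and is constant almost everywhere. Invariance of Haar measure makes $\ell$ a $W$-invariant seminorm. If $\ell=0$, then $A(tu)=o(t)$ for every $u$ and $\zeta$, contrary to Lemma 3.8. As $W$ is irreducible, $\ell$ is a norm.

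The theorem of Karlsson–Ledrappier [15] states that, for an integrable ergodic cocycle $Z_n$ of isometries of a proper metric space with drift $\ell$, there is almost surely a horofunction $b$ with $b(Z_ny)/n\to-\ell$. Apply it to the bounded $\Gamma$-valued cocycle that returns $ge^{nu}$ to a fundamental domain. By Lemma 3.1, the point of $\partial Y$ it provides is $\lim y_t$. This depends only on $[g,u]$; call it $\varphi[g,u]$.

For $w\in\mathfrak a$, put
$$\lambda_u(w)=\int_{\Gamma\backslash G}\Big(b_{\varphi[g,u]}(f(go))-b_{\varphi[g,u]}(f(ge^wo))\Big)\,dg.$$
Since $[ge^w,u]=[g,u]$, this is additive in $w$. It is locally bounded, and hence linear. Birkhoff's theorem and Lemma 3.1 give
$$\ell(u)\lambda_u(u')=\ell(u)\ell(u')\,\tau(\varphi[g,u],\varphi[g,u'])$$
for almost every $g$. The left side is linear in $u'$, and the right side is symmetric. So this is a symmetric bilinear form with $W$-invariant quadratic form $\ell^2$. It must be $c^2\langle u,u'\rangle$. ∎

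For $x=go$, define the convex $C^1$ function
$$\Phi_x(y)=\int_{\mathfrak a}\int_K|u|\,b_{\varphi[gk,u]}(y)\,dk\,d\mu(u).$$
Let $\operatorname{Crit}(x)$ be its minimum set in $Y$. These sets are equivariant.

**Lemma 4.3.** *Each $\Phi_x$ is proper and bounded below on $C$. Hence $\operatorname{Crit}(x)\cap C$ is compact and nonempty.*

*Proof.* Otherwise, $\Phi_x$ is nonincreasing along a ray to some $\zeta\in\partial C$. With $a(u)=\int_K\tau(\zeta,\varphi[gk,u])\,dk$, this means
$$\int|u|\,a(u)\,d\mu\ge0.$$
If $\tau(\eta,\eta')=-1$, then $\inf_y|V_y(\eta)+V_y(\eta')|=0$, so $\tau(\zeta,\eta)+\tau(\zeta,\eta')\le0$. By (3) and subsection 3.3, this applies to $\varphi[gk,u]$ and $\varphi[gk',-u]$ for almost every pair $(k,k')$. Thus $a(u)+a(-u)\le0$, and equality must hold for almost every $u$.

By Lemma 3.1 and dominated convergence, $A(tu)/t\to-c|u|a(u)$. This contradicts Lemma 3.8. ∎

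*Proof of Theorem 4.1(a).* Let $x=go$ and $y\in\operatorname{Crit}(x)$. Define an admissible map $v:\mathfrak a\to L^2(K;T_yY)$ by
$$v(u)(k)=|u|\,V_y(\varphi[gk,u]).$$
It has mean zero because $\nabla\Phi_x(y)=0$. For $u,u'$ in a common closed chamber, (3) gives $\langle v(u),v(u')\rangle\ge\langle u,u'\rangle$. Since $\|v(u)\|=|u|$, the map $v$ is $1$-Lipschitz on each closed chamber, and hence on $\mathfrak a$. Therefore
$$\int\|\nabla v\|^2d\mu\le r=\int\|v\|^2d\mu.$$
By Lemma 3.5, $v$ is linear. By Lemma 3.6, it descends to a continuous map on $\mathfrak p$.

So $\varphi$ agrees almost everywhere in each $G$-orbit with a continuous map $\partial X\to\partial C$, which is necessarily equivariant. Replace $\varphi$ by that map. Then $\Phi_x$ depends continuously on $x$, so the sets $\operatorname{Crit}(x)\cap C$ are locally bounded.

For nonzero $w\in T_xX$, write $\varphi(w)$ for the image of its endpoint and $b_w=b_{\varphi(w)}$. The argument above shows that, for every $x$ and $y\in\operatorname{Crit}(x)$, the map
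$$I(w)=|w|\,V_y(\varphi(w))$$
is a linear isometry on $T_xE$ for every maximal flat $E$ through $x$. For $w,w'\in T_xE$, continuity and (3) give $\langle V_z(\varphi(w)),V_z(\varphi(w'))\rangle\ge\cos\angle(w,w')$ at every $z\in Y$. Equality holds at $y$, so $\varphi$ preserves Tits angles.

Let $P_w$ be the minimum set of $b_w+b_{-w}$. It is the parallel set of the line through $y$ with velocity $I(w)$. Along the line $\sigma$ through $y$ with velocity $I(w')$, the derivative of $b_w$ at $y$ equals its limiting values at both ends. So $b_w$ is affine on $\sigma$, as is $b_{-w}$, and hence $\sigma\subseteq P_w$. The two lines therefore lie in a flat plane. It follows that $\exp_y\circ I$ embeds $T_xE$ isometrically, as a flat with boundary $\varphi(\partial E)$. ∎

Restricting $b_\zeta$ to this flat shows that, for every $\zeta\in\partial Y$,
$$w\mapsto-|w|\,\tau(\zeta,\varphi(w))\quad\text{is convex on }T_xE. \tag{4}$$

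Let $X'$ be either $X$ or some $gX_u$. For $x\in X'$, put
$$\Lambda(x)=\bigcap_{w\in T_xX'\setminus0}P_w .$$
This set contains $\operatorname{Crit}(x)$, with equality when $X'=X$. It is the minimum set of the average $\Phi'_x$ of the functions $b_w$ over the unit sphere of $T_xX'$.

**Lemma 4.4.** *If $Y$ extends strips, the sets $\Lambda(x)$, $x\in X'$, are subspaces and translates of one another.*

*Proof.* They are intersections of subspaces. Fix $x,x'\in X'$, and let $T:\Lambda(x)\to\Lambda(x')$ be the limit of the gradient flow of $\Phi'_{x'}$.

Let $\sigma$ be a line in $\Lambda(x)$. For each $w\in T_xX'$, it lies in $P_w$, so $\varphi(w)\in\partial P(\sigma)$. Thus $\varphi(\partial X')\subseteq\partial P(\sigma)$. Along the subspace $P(\sigma)=\mathbb R\times Y_\sigma$, the field $\nabla\Phi'_{x'}$ is therefore tangent, is invariant under translation, and has a constant $\mathbb R$-component. That component vanishes, since flow lines converge.

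Hence $T$ is a translate, and $\dim\Lambda(x)\le\dim\Lambda(x')$. By symmetry the dimensions agree, so $T$ is onto. ∎

*Proof of Theorem 4.1(b).* Identify any given maximal flat $E$ with $\mathfrak a$.

Suppose first that $Y$ contains no $r$-slab. By Lemma 3.2, each $\varphi(\partial E)$ bounds a unique flat $\Pi(E)$. The intersection of the $\Pi(E)$ over all $E\ni x$ is a flat with empty boundary, because $\varphi$ is injective. It contains $\operatorname{Crit}(x)$, which is therefore a single point $F(x)$.

Likewise, the intersection of the $\Pi(E')$ over all $E'$ containing the line $t+\mathbb Ru$, for a vertex $u$, is a line with ends $\varphi(\pm u)$. It contains $F(t+su)$ for all $s$. By Lemma 3.4 with $Z=\Pi(E)$, the equivariant map $F$ is totally geodesic on $E$. Every geodesic lies in some $E$, so this case is proved.

Now suppose that $Y$ extends strips. Fix $y_0\in Y_0=\operatorname{Crit}(o)$. By Lemmas 3.2 and 4.4, $P(Y_0)=Y_0\times Y_1$, where $Y_1$ is the factor through $y_0$, and
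$$\operatorname{Crit}(x)=Y_0\times\{F(x)\}$$
for a locally bounded map $F:X\to Y_1$.

*The map $F$ is totally geodesic.* For a vertex $u$, let $\Lambda_u(t)$ be the subspace of Lemma 4.4 for the parallel set of the direction $u$ in $E$. It contains $F(t)$. Also, $\Lambda_u(t+su)=\Lambda_u(t)$, since both are defined by the same pairs of boundary points. The subspace
$$Z=Y_1\cap\bigcap_uP(\Lambda_u(0))$$
contains $F(E)$. The translates of $\Lambda_u(0)$ cut out on $Z$ the leaves of a parallel distribution $\mathcal K_u$, and $F(t)$ and $F(t+su)$ lie in the same leaf.

Suppose a line $\sigma$ through $F(0)$ is tangent to $\mathcal K_u\cap\mathcal K_{u'}$, with $u$ and $u'$ adjacent, and let $\zeta^\pm$ be its ends. Let $\mathcal O$ be the set of $\eta\in\partial X$ for which $b_{\varphi(\eta)}$ is affine on $\sigma$. This is the zero set of the nonnegative function
$$-\tau(\zeta^+,\varphi(\eta))-\tau(\zeta^-,\varphi(\eta)).$$
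By (4), $\mathcal O$ is convex in the sense of Lemma 3.3. Since $\sigma\subseteq\Lambda_u(0)\cap\Lambda_{u'}(0)$, it contains the boundaries of both parallel sets. So $\mathcal O=\partial X$.

Then $\Phi_0$ is affine on $\sigma$ and has a minimum at $F(0)$, so $\sigma\subseteq\operatorname{Crit}(0)$. This is impossible, as $\sigma\subseteq Y_1$. Lemma 3.4 now shows that $F$ is totally geodesic on each $E$, and hence on $X$. Being locally bounded, it is continuous.

*The group fixes a point of $Y_0$.* The group $\Gamma$ permutes the sets $\operatorname{Crit}(x)$. It therefore preserves the convex product $Y_0\times F(X)$ with its splitting, and it acts on $Y_0$.

Let $\zeta^\pm$ be the ends of a line in $Y_0$. Every $b_{\varphi(\eta)}$ is affine on that line, so $\tau(\zeta^+,\varphi(\eta))=-\tau(\zeta^-,\varphi(\eta))$. By (4), the function $|w|\tau(\zeta^+,\varphi(w))$ is linear on every maximal flat. In particular, $\tau(\zeta^+,\varphi(\cdot))$ takes opposite values at opposite points of $\partial X$. Two points of the same $G$-orbit have a common opposite, so it is $G$-invariant. It thus defines a $W$-invariant linear function on $\mathfrak a$, which is zero. Hence, along every $\operatorname{Crit}(x)$, the fields $V(\varphi(\eta))$ are orthogonal to the factor $Y_0$.

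Write $\operatorname{Crit}(x)\cap C=B_x\times\{F(x)\}$, where $B_x$ is compact and nonempty. These sets stay at bounded distance from $f(x)$. Let $p\in B_x$, and let $x_t$ be a ray from $x$ to a point $\eta$ to which Lemma 4.2 applies. The segments from $(p,F(x))$ to points of $\operatorname{Crit}(x_t)\cap C$ converge to the ray to $\varphi(\eta)$. That ray lies in $C$, projects into $F(x_{[0,\infty)})$, and is orthogonal to $Y_0$. So it is $\{p\}\times F(x_{[0,\infty)})$.

Such rays $x_t$ are dense. Hence $\{p\}\times F(X)\subseteq C$, and $B_x$ does not depend on $x$. It is therefore $\Gamma$-invariant, and its circumcenter $p_0$ is fixed. The map $x\mapsto(p_0,F(x))$ is equivariant and totally geodesic. ∎

*Proof of Theorem 1.1.* Let $Y$ be the universal cover of $N$, and let $\rho:\pi_1(M)\to\pi_1(N)$ represent the homotopy class. The group $\Gamma=\pi_1(M)\cap G$ is normal and of finite index in $\pi_1(M)$.

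To find $C_0$, choose a flat $\Pi\subseteq Y$ of largest dimension, possibly a point, on which each $\rho(\gamma)$, $\gamma\in\Gamma$, has bounded displacement. Then $\Gamma$ fixes $\partial\Pi$ pointwise. By property (T), it has no nontrivial homomorphism to $\mathbb R$, so it preserves the corresponding Busemann functions. Hence it preserves each cross-section $C_0$ of $P(\Pi)=\Pi\times C_0$.

Suppose $\Gamma$ fixes the end of a ray $\sigma$ in $C_0$. Then each $\rho(\gamma)$ has bounded displacement on the half-flat $\Pi\times\sigma$. Choose $h_j\in\pi_1(N)$ with $h_j\sigma(j)$ bounded. By discreteness, after passing to a subsequence, $h_j\rho h_j^{-1}$ is independent of $j$ on $\Gamma$. The half-flats $h_1^{-1}h_j(\Pi\times\sigma)$ subconverge to a flat of dimension $\dim\Pi+1$ on which each $\rho(\gamma)$ has bounded displacement. This contradicts the choice of $\Pi$. Theorem 4.1(b) thus gives a $\Gamma$-equivariant totally geodesic map $F$.

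The rest uses the averaging device of [6]. Any weighted center of mass of finitely many totally geodesic maps $X\to Y$ at bounded distance from one another is totally geodesic. Indeed, they carry a given line either to points or to parallel lines in some $\mathbb R\times Y_\sigma$, where the center of mass is computed in each factor.

Averaging the maps $\rho(\gamma)^{-1}F\gamma$ over $\pi_1(M)/\Gamma$ gives a $\pi_1(M)$-equivariant totally geodesic map, again denoted $F$. Any two equivariant maps are homotopic along geodesics, so this proves (a). Averaging two totally geodesic maps with varying weights proves (c).

For (d), assume $S$ is connected. The given map induces a homomorphism $\rho$ on $\pi_1(S)\times\pi_1(M)$. For $\alpha\in\pi_1(S)$, the map $\rho(\alpha)F$ is totally geodesic and $\pi_1(M)$-equivariant. Take a continuous $\chi\ge0$ on the universal cover of $S$ whose translates form a locally finite partition of unity. Over the point $s$, average the maps $\rho(\alpha)F$ with weights $\chi(\alpha^{-1}s)$. The result is continuous, equivariant, and totally geodesic on each fiber.

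For (b), note that $F$ multiplies lengths by a constant $c\ge0$, since $X$ is irreducible. Let $F'$ be an equivariant $C^1$ map. Let $L(t)$ be the mean, over unit vectors $w\in TM$, of the distance between the $F'$-images of the ends of the lifted geodesic segment of length $t$ with initial vector $w$. The function $L$ is subadditive. Also $L(t)/t\to c$, because $F'$ is at bounded distance from $F$. Hence, for all $t>0$,
$$c\le L(t)/t\le\operatorname{mean}|dF'(w)|\le\big(\operatorname{mean}|dF'(w)|^2\big)^{1/2}.$$
The last mean is a fixed multiple of the energy. Equality holds throughout exactly when $F'$ carries each unit-speed geodesic to a geodesic of speed $c$, which every totally geodesic map in the class does. ∎
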